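\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\tM}{{\widetilde{\mathcal M}}}
\newcommand{\tB}{{\widetilde{\mathcal B}}}
\newcommand{\hA}{{\widehat A}}
\newcommand{\hhp}{{{\mathfrak h}^\perp}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\hess}{\operatorname{Hess}}
\newcommand{\crit}{\operatorname{Crit}}
\newcommand{\spf}{\operatorname{sf}}
\newcommand{\SF}{\operatorname{SF}}
\newcommand{\CS}{\operatorname{CS}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
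\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[A Connected Sum Formula for Compact Lie Groups]
{A Connected Sum Formula for the Casson Invariants of Compact Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define a Casson invariant of rational homology 3-spheres for every
compact connected Lie group and compute it on connected sums. For $SU(3)$
and integral homology spheres this gives the formula of Boden and Herald.
\end{abstract}

\maketitle

\section{Introduction}

Boden and Herald defined an $SU(3)$ Casson invariant of integral homology
3-spheres in \cite{bh1}, and they proved in \cite{bh2} that
\begin{equation}\label{bh}
\la_{SU(3)}(X_1\#X_2)=\la_{SU(3)}(X_1)+\la_{SU(3)}(X_2)
+4\la_{SU(2)}(X_1)\la_{SU(2)}(X_2).
\end{equation}
We extend their invariant to an invariant $\la_G(X)\in\RR$, where $G$ is
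any compact connected Lie group and $X$ is any oriented rational homology
3-sphere (Proposition \ref{exist}), and we extend (\ref{bh}) to the same
generality.

Fix a maximal torus $T\subset G$. By a {\it Levi subgroup} we mean the
centralizer $L$ of a subtorus of $T$. There are finitely many, and they are
connected. Write $Z(L)$ for the center and $W_L$ for the Weyl group. An
ordered pair $(L_1,L_2)$ is {\it complementary} if $Z(L_1)Z(L_2)=T$ and
$Z(G)$ has finite index in $Z(L_1)\cap Z(L_2)$.

\begin{thm}\label{main}
For every compact connected Lie group $G$ and all rational homology
3-spheres $X_1$ and $X_2$,
$$\la_G(X_1\#X_2)=\sum_{(L_1,L_2)}\frac{|W_{L_1}|\,|W_{L_2}|}{|W_G|}\;
\frac{\la_{L_1}(X_1)\,\la_{L_2}(X_2)}{[Z(L_1)\cap Z(L_2):Z(G)]},$$
where the sum is over the complementary pairs of Levi subgroups.
\end{thm}

For example, let $G$ be simple of rank two and let the $X_i$ be integral
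homology spheres. The formula then has the shape of (\ref{bh}), and the
coefficient of the last term is $4$ for $SU(3)$, $11/2$ for $Sp(2)$, and
$23/3$ for $G_2$. For the unitary groups, the formulas in all ranks combine
into one identity. Set
$$F_X(x)=\sum_{n\ge1}n\,\la_{U(n)}(X)\,x^n\in\RR[[x]].$$
The linear coefficient is $|H_1(X;\ZZ)|$, so $F_X$ has an inverse
$F_X^{-1}$ under composition. For an integral homology sphere,
$\la_{U(n)}=\la_{SU(n)}$.

\begin{thm}\label{unitary}
For all rational homology 3-spheres $X_1$ and $X_2$,
$$u\,F^{-1}_{X_1\#X_2}(u)=F^{-1}_{X_1}(u)\,F^{-1}_{X_2}(u).$$
\end{thm}

Taking logarithms gives one additive invariant in each rank.

\begin{cor}\label{additive}
For $n\ge2$, the coefficient of $x^{n-1}$ in
$-\frac{1}{n(n-1)}\big(x/F_X(x)\big)^{n-1}$ is additive under connected
sum. On integral homology spheres it is $\la_{SU(n)}$ plus a polynomial in
$\la_{SU(2)},\dots,\la_{SU(n-1)}$. For $n=3,4$ it equals
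$$\la_{SU(3)}-2\la_{SU(2)}^2,\qquad
\la_{SU(4)}-6\la_{SU(2)}\la_{SU(3)}+\tfrac{20}{3}\la_{SU(2)}^3 .$$
\end{cor}

Connected sum formulas for two variants of $\la_{SU(3)}$ were proved by
Boden, Herald and Kirk \cite{bhk} and by Cappell, Lee and Miller
\cite{clm2}. Walker \cite{walker} extended Casson's invariant to rational
homology spheres. A program for general groups was announced in
\cite{clm1}, and Curtis \cite{curtis} carried it out for $SO(3)$, $U(2)$,
$Spin(4)$ and $SO(4)$. The closest work in higher rank is that of Bai and
Zhang \cite{bz} (see also \cite{bai}). They prove that $SU(n)$ Casson
invariants of integral homology spheres exist for all $n$, using weights
that are constructed inductively and are not unique. We take from them the
idea of an equivariant index with real multiplicities, and the observation
that equivariant Morse counts are related to tom Dieck's universal Euler
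characteristic. We know of no earlier connected sum formula for $SU(n)$
with $n\ge4$. Our weights are given by a closed formula. We do not claim
that they match the $SU(4)$ normalization of \cite{bz}, or Walker's when
$H_1(X;\ZZ)\ne0$.

The proof of Theorem \ref{main} uses the action of $T$ on the based moduli
space. This action defines an Euler characteristic with values in a ring.
Its coefficients are the invariants $\la_L(X)$ (Proposition \ref{levi}),
and it is multiplicative under connected sum (Proposition \ref{mult}). The
rest of this section sets up the gauge theory.

Fix a metric and a basepoint $x_0$ on $X$, and an invariant inner product
on the Lie algebra of $G$. Principal $G$-bundles $P\to X$ are classified by
the finite group $H^2(X;\pi_1G)\cong H_1(X)\otimes\pi_1G$. Since
$\pi_1T\to\pi_1G$ is onto, each of them reduces to $T$, and hence carries a
flat connection that reduces to $T$. We use $L^4_1$ connections, which are
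continuous, and $L^4_2$ gauge transformations. Let $\tB$ be the Banach
manifold of isomorphism classes of triples $(P,A,p)$, where $A$ is a
connection and $p\in P_{x_0}$. All bundles $P$ are allowed, and we often
write $A$ for the triple. The group $G$ acts on $\tB$ through $p$. The
stabilizer $\Ga_A$ is the centralizer of the holonomy, and we identify it
with the group of gauge transformations fixing $A$. We call $A$
{\it irreducible} if $\Ga_A/Z(G)$ is finite.

We use holonomy perturbations as in \cite{taubes} and \cite[\S3.2]{km}. Let
$q_1,\dots,q_k$ be immersions of $S^1\times D^2$ in $X$ that agree near
$\{1\}\times D^2$, let $\mu$ be a bump 2-form on $D^2$ of integral one, and
let $u:G^k\to\RR$ be smooth and conjugation invariant. These data define a
{\it cylinder function}
$$\tau(A)=\int_{s\in D^2}u\big(\hol_{q_1(\cdot,s)}A,\dots,
\hol_{q_k(\cdot,s)}A\big)\,\mu.$$
An {\it admissible} function is a smooth function
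$h=\phi(\tau_1,\dots,\tau_m)$ of finitely many cylinder functions. It
{\it avoids} a subset of $X$ if all its solid tori do. By the formula for
the derivative of holonomy, the $L^2$ gradient $\nabla h$ is a smooth map
from $C^0$ connections to $C^0$ forms with bounded derivatives, and
$\hess_Ah=D_A\nabla h$ is symmetric and uniformly bounded on $L^2$. Set
$$\|h\|=\sup_A\Big(|h(A)|+\sum_{j=0}^2\|D^j_A\nabla h\|_{C^0}
+\|\hess_Ah\|_{L^2\to L^2}\Big).$$
``Small'' always refers to this norm. Multiplication by a fixed admissible
function is a bounded operator.

Normalize the Chern-Simons functional $\CS$ to have gradient $*F_A$. Put
$\zeta_h(A)=*F_A+\nabla h(A)$, let $\tM_h\subset\tB$ be the zero set of
$\zeta_h$, and let $\MM_h=\tM_h/G$. Then
$\tM_0=\operatorname{Hom}(\pi_1X,G)$ is compact. By Uhlenbeck compactness
\cite{weh}, any neighborhood of $\tM_0$ contains $\tM_h$ for all
sufficiently small $h$.

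Let $V$ be a Euclidean or Hermitian bundle with a metric connection $a$,
and let $R$ be a bounded symmetric operator on $V$-valued $L^2$ 1-forms.
Put $Q=*d_a+R$ and
$$K(\xi,b)=(d_a^*b,\ d_a\xi+Qb),\qquad
(\xi,b)\in\Omega^0(V)\oplus\Omega^1(V).$$
This operator is self-adjoint, with domain $L^2_1$ and compact resolvent.
We write it as $K_a$ when $R=0$. Call $(a,R)$ {\it integrable} if $Qd_a=0$.
In that case $\dim\ker K=\beta^0+\beta^1$, where $\beta^0=\dim\ker d_a$ and
$\beta^1=\dim(\ker Q/\im d_a)$, and we set
$$z=\beta^1-\beta^0+\rk V.$$
For Hermitian $V$, all dimensions and multiplicities are complex. If
$A\in\tM_h$, then $(A,\hess_Ah)$ is integrable on $\ad P$ by gauge
invariance, and we denote its operator by $K_{A,h}$. We call $h$
{\it regular} if $\beta^1=0$ at every point of $\tM_h$.

The spectral flow $\spf(K_0,K_1)\in\frac12\ZZ$ counts eigenvalues crossing
zero upward, and an eigenvalue that starts or ends at zero counts one half.
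It is taken along any path of bounded perturbations of $K_0$. The integer
\begin{equation}\label{SF}
\SF(K_0,K_1)=\spf(K_0,K_1)+\tfrac12(\dim\ker K_1-\dim\ker K_0)
\end{equation}
is the spectral flow in the $(-\ep,-\ep)$ convention.

\begin{prop}\label{exist}
There are arbitrarily small regular $h$. For all sufficiently small regular
$h$ the set $\MM_h$ is finite, and with the weights $\omega$ of formula
{\rm(\ref{weight})} below,
$$\la_G(X)=\sum_{[A]\in\MM_h}\omega(A)$$
depends only on $G$ and the oriented manifold $X$. Moreover:
\begin{enumerate}
\item[(i)] If $A$ is irreducible, then $\omega(A)=\pm1/[\Ga_A:Z(G)]$, with
sign given by spectral flow.
\item[(ii)] $\la_{U(1)}(X)=|H_1(X;\ZZ)|$ and
$\la_{G\times G'}=\la_G\la_{G'}$.
\item[(iii)] $\la_G(-X)=(-1)^{\rk G-\dim Z(G)}\la_G(X)$.
\item[(iv)] On integral homology spheres, $\la_G=\la_{G/Z(G)}$, the
invariant $\la_{SU(2)}$ is Casson's in Walker's normalization, and
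$\la_{SU(3)}$ is the invariant of Boden and Herald.
\end{enumerate}
\end{prop}

\section{Twisted Euler Characteristics}

This section is finite dimensional. The ring below is a quotient, over
$\RR$, of tom Dieck's Euler ring of $T$ \cite[IV.1]{td}. When $\nu=0$, the
Morse-theoretic formulas are familiar from the equivariant gradient degree
\cite{geba}.

Let $\Lambda$ be the real vector space with one basis element $y_S$ for
each subtorus $S\subset T$. For a closed subgroup $H$ with identity
component $H_0$, put $y_H=y_{H_0}/|\pi_0H|$. Define
$$y_Hy_{H'}=\begin{cases}y_{H\cap H'}&\text{if }HH'=T,\\
0&\text{otherwise.}\end{cases}$$
This is consistent: if $HH'=T$, then both $H\times H'$ and
$H_0\times H'_0$ map onto $T$, so
$[H\cap H':H_0\cap H'_0]=|\pi_0H||\pi_0H'|$. Thus $\Lambda$ is a
commutative ring with unit $y_T$. For a nontrivial character $w$ of $T$,
put $y_w=y_{\ker w}$. Then $y_w^2=0$. The product $y_Hy_w$ depends on $w$
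only through $\pm w|_{H_0}$, and it vanishes if this restriction is
trivial.

An {\it index} for a subtorus $S$ is a pair $\nu=(\ep,(m_w))$. Here
$\ep\in\ZZ/2$, and the $m_w$ are real numbers, almost all zero, indexed by
the nontrivial characters of $S$ up to sign. Indices form an abelian group.
To restrict an index to a smaller torus, keep $\ep$, add the $m_w$ whose
characters have the same restriction up to sign, and discard those whose
characters become trivial. A real representation $N$ of $S$ has an index
$[N]$, given by $\dim N$ mod 2 and the multiplicities of its
two-dimensional irreducible summands.

For an index $\nu$ for $H_0$, extend each $w$ to $T$ in any way and put
$$e(H,\nu)=(-1)^\ep\,y_H\prod_w(1-m_wy_w).$$
Suppressing restrictions from the notation, we have
\begin{equation}\label{eprod}
e(H,\nu)\,e(H',\nu')=\begin{cases}e(H\cap H',\nu+\nu')&\text{if }HH'=T,\\
0&\text{otherwise.}\end{cases}
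\end{equation}

\begin{defn}
Let $M$ be a finite $T$-CW complex. An {\bf index field} $\nu$ assigns to
each $x\in M$ an index for the identity component of its stabilizer, in
such a way that $\nu|_S$ is locally constant on $M^S$ for each subtorus
$S$. The {\bf twisted Euler characteristic} is
$$\chi(M,\nu)=\sum_{\text{\rm cells }T/H\times D^d}(-1)^d\,e(H,\nu)
\in\Lambda.$$
\end{defn}

Fix $H$ and an index $\nu_0$. Let $M'\subset M^H$ be the union of the
components on which $\nu|_{H_0}=\nu_0$, and let $M''\subset M'$ consist of
the points with stabilizer larger than $H$. The signed number of cells of
type $(H,\nu_0)$ is the ordinary Euler characteristic of $(M'/T,M''/T)$.
Hence $\chi(M,\nu)$ is an equivariant homotopy invariant. It is defined for
compact smooth $T$-manifolds, since these are finite $T$-CW complexes
\cite{illman}.

An invariant function is {\it equivariantly Morse} if it is Morse-Bott and
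its critical orbits are isolated. Such functions are dense among invariant
functions, and they are $C^2$ open \cite{was}. We write $N^\pm$ for the
positive and negative bundles of the Hessian.

\begin{lem}\label{morse}
Let $\nu$ be an index field on a compact $T$-manifold $M$, and let $f,f'$
be invariant Morse-Bott functions.
\begin{enumerate}
\item[(i)] If $M$ is closed, then $\chi(M,\nu)=\chi(\crit f,\nu+[N^-])$.
\item[(ii)] If $f=f'$ near $\partial M$, with no critical points on
$\partial M$, then $\chi(\crit f,\nu+[N^-])=\chi(\crit f',\nu+[N^-])$.
\end{enumerate}
\end{lem}

\begin{proof}
Up to equivariant homotopy, a closed $M$ is built by attaching the disk
bundles of $N^-$ \cite{was}. Over a cell $T/H\times D^d$ of $\crit f$, this
bundle is $(T\times_HN)\times D^d$ for a representation $N$ of $H$. So it
suffices to show that the cells of the pair $T\times_H(DN,SN)$ contribute
$e(H,\nu+[N])$.

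We use induction on $\dim N$, for all $H$ at once. Split off an irreducible
summand $N'$, with kernel $H'$, and decompose $(DN',SN')$ into $H$-cells.
There are four cases.
\begin{itemize}
\item If $N'$ is trivial, there is one fixed 1-cell.
\item If $N'$ is a sign representation, there is a fixed 0-cell and a
1-cell of type $H/H'$, and $y_{H'}=2y_H$.
\item If $N'$ is a plane on which $H_0$ acts trivially, there is a fixed
0-cell, together with a 1-cell and a 2-cell of type $H/H'$.
\item If $N'$ is a plane with a character $w$ that is nontrivial on $H_0$,
there is a fixed 0-cell and a 1-cell of type $H/H'$, and $y_{H'}=y_Hy_w$.
\end{itemize}
By induction, adding $N'$ multiplies the contribution by $-1$, $1-2$, $1$
and $1-y_w$ respectively. This is the effect on $e$ of adding $[N']$, which
proves (i).

For (ii), pull $\nu$ back to the double of $M$. Extend $f$ and $f'$ by the
same equivariantly Morse function on the second half, and apply (i).
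\end{proof}

\begin{lem}\label{props}
Let $M,M'$ be closed $T$-manifolds with index fields $\nu,\nu'$.
\begin{enumerate}
\item[(i)] $\chi(M\times M',\nu+\nu')=\chi(M,\nu)\chi(M',\nu')$.
\item[(ii)] $\chi(M,-\nu-[TM])$ is obtained from $\chi(M,\nu)$ by the
substitution $y_S\mapsto(-1)^{\dim T/S}y_S$.
\item[(iii)] Passing to a $d$-fold equivariant covering multiplies $\chi$
by $d$.
\item[(iv)] Let $\pi_S:\Lambda\to\Lambda$ fix $y_{S'}$ for $S'\supset S$
and annihilate the other basis elements. Then
$\pi_S\chi(M,\nu)=\chi(M^S,\nu^S)$, where $\nu^S$ keeps $\ep$ and those
$m_w$ with $w|_S$ trivial.
\item[(v)] Pulling back the action and $\nu$ along a surjection of tori $p$
transforms $\chi$ by the ring homomorphism $y_H\mapsto y_{p^{-1}H}$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose equivariantly Morse functions $f,f'$. Applying Lemma \ref{morse} to
$f+f'$ reduces (i) to the case of $T/H\times T/H'$. There every stabilizer
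is $H\cap H'$, and the quotient is the torus $T/HH'$. So (i) follows from
(\ref{eprod}).

For (ii), compute with $-f$. A critical orbit $T/H$ contributes
$$e(H,-\nu-[TM]+[N^+])=(-1)^{\dim T/H}e(H,-\nu-[N^-]),$$
and this is the image of $e(H,\nu+[N^-])$ under the substitution.

The other parts hold cell by cell. In (iii), an orbit $T/H$ is covered by
orbits $T/H_i$ with $\sum[H:H_i]=d$, and $y_{H_i}=[H:H_i]y_H$. In (iv), a
nonzero product $y_Hy_{w_1}\cdots y_{w_k}$ survives $\pi_S$ exactly when
$H$ and all the $\ker w_i$ contain $S$. In (v), taking preimages preserves
intersections, finite indices and kernels of characters.
\end{proof}

\section{Local Models and the Index}

We begin with the usual Kuranishi reduction. Let $\hA$ be a smooth flat
based connection, and write $\ker d_\hA^*=\HH\oplus\cC$ for the splitting
into harmonic and coexact 1-forms. The operator $*d_\hA$ is invertible on
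$\cC$. Hence, for $x$ in a small closed ball $D\subset\HH$ and for small
$h$, the equation
$$\Pi_\cC\,\zeta_h(\hA+x+b)=0$$
has a unique solution $b=b_h(x)$ in a small ball $D_\cC\subset\cC$. By the
slice theorem, $U=G\times_{\Ga_\hA}(D\times D_\cC)$ is a neighborhood of
the orbit of $\hA$ in $\tB$. Put
$$Y=G\times_{\Ga_\hA}D,\qquad \iota_h[g,x]=g\cdot(\hA+x+b_h(x)),\qquad
f_h=(\CS+h)\circ\iota_h.$$
We call this a {\it chart}. The gradient of $f_h$ along $D$ is
$\Pi_\HH\zeta_h$. It follows, using $d_A^*\zeta_h(A)=0$, that $\iota_h$
identifies $\crit f_h$ with $\tM_h\cap U$. By the implicit function
theorem, $\iota_h$ depends continuously on $h$ in $C^1$, and $f_h$ does so
in $C^2$. Both are smooth in finite dimensional linear families of
perturbations, and
\begin{equation}\label{var}
f_{h+tg}=f_h+t\,g\circ\iota_h+O(t^2).
\end{equation}
Charts may be taken as small as we like. Finitely many of them cover
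$\tM_0$, and so they cover $\tM_h$ for all small $h$. In particular $\tM_h$
is compact.

We next attach an index to $A\in\tM_h$. Let $S\subset T$ be a subtorus
fixing $A$. It acts by gauge transformations and splits
$\ad P=V_0\oplus\bigoplus_wV_w$, where $S$ acts trivially on the real
bundle $V_0$ and by the character $w$ on the Hermitian bundle $V_w$. The
operator $K_{A,h}$ respects this splitting and is complex linear on $V_w$.
For a flat unitary connection $a$ on $V$, let
$$\rho(a;V)=\eta(K_a)-\rk V\cdot\eta(K_{\rm triv})$$
be the Atiyah-Patodi-Singer invariant, which does not depend on the metric
\cite{aps}.

\begin{defn}\label{index}
Let $S$ be the identity component of $T\cap\Ga_A$. Choose a flat connection
$\hA$ on $P$ that is fixed by $S$ and $C^0$ close to $A$, and a flat
connection $\Theta$ on $P$ that reduces to $T$. The {\bf index} of $A$ is
$\nu(A)=(\ep,(m_w))$, where
\begin{align*}
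\ep&=\spf(K_\Theta,K_{A,h})+\tfrac12\big(z(A;\ad P)-z(\Theta;\ad P)\big)
\mod 2,\\
m_w&=-\tfrac12\rho(\hA;V_w)-\spf(K_\hA,K_{A,h};V_w)-\tfrac12z(A;V_w).
\end{align*}
\end{defn}

The center of a chart containing $A$ can serve as $\hA$. The expression for
$\ep$ is an integer by (\ref{SF}). All the terms are additive under direct
sums and unchanged by complex conjugation. So the same formulas, applied to
a subtorus of $S$, give the restriction of $\nu(A)$.

\begin{lem}
There is an $r>0$, depending only on $X$ and $G$ with their metrics, such
that $\nu(A)$ does not depend on $\Theta$, or on $\hA$ subject to
$\|A-\hA\|_{C^0}<r$.
\end{lem}

\begin{proof}
Let $a,a'$ be flat unitary connections on $V$. By the index theorem on
$[0,1]\times X$ \cite{aps}, the number
$\rho(a')-\rho(a)-2\spf(K_a,K_{a'})$ is a fixed multiple of their relative
Chern-Simons invariant. By flatness, that invariant is a fixed multiple of
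$\int\operatorname{tr}(a'-a)^3$. Representation varieties have finitely
many components, so for $\rk V\le\dim G$ it takes finitely many values
modulo $\ZZ$. It therefore vanishes when $a'-a$ is small enough in $C^0$.
This deals with $m_w$.

Now let $\Theta,\Theta'$ be two choices. Both have
$\beta^0\equiv\rk G$ mod 2, so by (\ref{SF}) we must show that
$\SF(K_\Theta,K_{\Theta'})$ is even. Since $\Omega_3(BT)=0$, the two
$T$-reductions extend over compact oriented 4-manifolds $W,W'$ bounded by
$X$. On the closed manifold $W\cup([0,1]\times X)\cup-W'$ we obtain an
oriented bundle ${\bf V}$ extending $\ad P$. Over $W$ and $W'$ it is the
sum of $\RR^{\rk G}$ and a complex bundle.

Let $\operatorname{ind}$ denote the real index of the twisted
anti-self-duality operator. By the index theorem,
$\operatorname{ind}({\bf V})-\dim G\cdot\operatorname{ind}(\RR)
=-2p_1({\bf V})$ is even. Cut along the two copies of $X$, using the
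spectral boundary conditions of $K+\delta$ for small $\delta>0$. The pieces
$W$ and $W'$ contribute even numbers to this difference, because
$\dim G\equiv\rk G$ mod 2. The cylinder contributes
$\pm\SF(K_\Theta,K_{\Theta'})$, which is therefore even.
\end{proof}

From now on, charts have $C^0$ radius less than $r$. Taking $h=0$ defines
$\nu$ on the central orbit $G/\Ga_\hA$ of a chart. This is an index field.
Indeed, the centralizer of a subtorus $S$ is transitive on each component
of $(G/\Ga_\hA)^S$, and its action does not change the bundles $V_w$. Let
$\nu_Y$ be the pullback of this field under $Y\to G/\Ga_\hA$. It does not
depend on $h$.

\begin{lem}\label{local}
Suppose that the chart and $h$ are small enough. Let $y\in\crit f_h$ and
$A=\iota_h(y)$. On the isotypic summand of $T_yY$ corresponding to $V=V_0$
or $V_w$, the Hessian of $f_h$ has nullity $z(A;V)$. Moreover
$$\nu(A)=\nu_Y(y)+[N^-_y].$$
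\end{lem}

\begin{proof}
After changing the framing of $\hA$, we may assume $y=[1,x]$. Work on one
summand $V$, and let $n_+,n_-,n_0$ be the numbers of positive, negative and
zero eigenvalues of the Hessian there. The space $T_yY$ is the sum of $\HH$
and the tangent space of $G/\Ga_\hA$, and the latter lies in the kernel.
Thus $n_++n_-+n_0=z(\hA;V)$. By Definition \ref{index}, it is enough to
prove
\begin{equation}\label{inertia}
n_0=z(A;V),\qquad n_+-n_-=2\spf(K_\hA,K_{A,h};V).
\end{equation}

The operator $K=K_{A,h}$ differs from $K_\hA$ by an operator of small norm.
So $2\spf$ is the signature of $K$ on the span $\cE$ of its eigenvectors
with small eigenvalue. Put $Q=*d_A+\hess_Ah$. Since $Qd_A=0$, the operator
$K^2$ preserves the degree of forms. Hence $\cE=\cE^0\oplus\cE^1$, and
$\cE^0$ is $L^2_1$ close to $\ker d_\hA$. On $\cE$, the operator $K$ is the
sum of $Q$ and an off-diagonal part. These annihilate each other, and the
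off-diagonal part has symmetric spectrum. Thus $2\spf$ is the signature of
$Q$ on $\cE^1$.

Let $J$ be a space of sections close to $\ker d_\hA$, and let $a$ be a
connection close to $\hA$. Let $K(J,a)$ be the compression to
$J^\perp\oplus\Omega^1$ of
$$(\xi,b)\mapsto(d_a^*b,\ d_a\xi+Qb),$$
where $Q$ is kept fixed. The form $\langle d_a\xi,d_A\xi\rangle$ is
coercive on $J^\perp$. If $(\xi,b)$ is in the kernel, pairing
$d_a\xi+Qb=0$ with $d_A\xi$ therefore gives $\xi=0$. Coercivity also shows
that $\{b\in\ker Q: d_a^*b\in J\}$ is a complement of $d_A(J^\perp)$ in
$\ker Q$. Hence
$$\dim\ker K(J,a)=\beta^1(A)+\beta^0(\hA)-\beta^0(A)$$
for all such $(J,a)$. The small eigenvalues vary continuously, so their
signature is constant along a short path from $(\cE^0,A)$ to
$(\ker d_\hA,\hA)$.

At the first endpoint, the small eigenspace is $\cE^1$, and the operator
acts on it as $Q$. At the second, the block of the operator on the
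orthogonal complement of $\HH$ is invertible. Block elimination is a path
of congruences near the identity. So the nullity and the signature of the
small eigenvalues are those of the Schur complement on $\HH$. That
complement is $v\mapsto\Pi_\HH Q(v+b)$, where $b\in\cC$ solves
$\Pi_\cC Q(v+b)=0$, and this is the Hessian of $f_h|_D$. Adding the
$\rk V-\beta^0(\hA)$ orbit directions gives (\ref{inertia}).
\end{proof}

In particular, a small $h$ is regular exactly when $f_h$ is equivariantly
Morse in each chart, and then $\MM_h$ is finite. To produce such $h$, fix a
closed ball $B\subset X$ and embedded loops in $X\setminus B$ that generate
$\pi_1X$ and agree near a common basepoint. Joining that point to $x_0$
gives a smooth equivariant map $\hol:\tB\to G^k$.

\begin{lem}\label{abund}
For small enough charts and small $h$, the map $\hol\circ\iota_h$ is an
embedding of $Y$, and $\hol$ is injective on $\tM_h$. If $C\subset\tB$ is a
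compact invariant submanifold embedded by $\hol$, then every smooth
invariant function on $C$ is a $C^2$ limit of cylinder functions avoiding
$B$.
\end{lem}

\begin{proof}
The map $\hol$ is injective on $\tM_0$. By de Rham's theorem, the
derivative of $\hol\circ\iota_0$ at $\hA$ identifies the tangent space of
$Y$ with the space of 1-cocycles of $\pi_1X$, so it is injective. Hence
$\hol\circ\iota_0$ is an embedding for small $D$, and so is the $C^1$ close
map $\hol\circ\iota_h$.

Suppose that $h_i\to0$ and that $\tM_{h_i}$ contains two distinct points
with the same holonomy. Along a subsequence both converge to the same point
of $\tM_0$. They then eventually lie in one chart, a contradiction.

Finally, a smooth invariant function on $C$ has the form $u\circ\hol$ with
$u$ smooth and invariant on $G^k$. Thicken the loops and let $\mu$
concentrate at the center of $D^2$. The resulting cylinder functions
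converge to $u\circ\hol$ in $C^2$ on $C$, because $C$ is a compact smooth
family of continuous connections.
\end{proof}

\begin{lem}\label{generic}
Regularity is an open condition on small $h$. For every small $h$ there are
arbitrarily small admissible $g$ avoiding $B$ such that $h+g$ is regular.
\end{lem}

\begin{proof}
Nondegeneracy of the critical orbits in a compact subset of a chart is an
open condition. So we may treat one chart at a time, enlarging $D$ slightly
to deal with boundary points. Order the orbit type strata $Y_1,Y_2,\dots$
so that each $Y_1\cup\dots\cup Y_j$ is closed. Suppose that the critical
orbits of $f_h$ in $Y_1\cup\dots\cup Y_{j-1}$ are nondegenerate. They are
isolated, and under perturbation they persist uniquely, with the same orbit
type. So $C=Y_j\cap\crit f_h$ is compact, and for $h'$ near $h$ the
critical points of $f_{h'}$ in $Y_j$ stay near $C$.

A point of $Y_j$ is critical exactly when it is critical for the induced
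function on the manifold $Y_j/G$. By Lemma \ref{abund}, there are cylinder
functions $g_1,\dots,g_m$ avoiding $B$ whose differentials span the
cotangent spaces of $Y_j/G$ along $C/G$. By (\ref{var}) and Sard's theorem,
adding a generic small $\sum t_ig_i$ to $h$ makes the induced function
Morse. There are then finitely many critical orbits in $Y_j$.

Let $O$ be one of them. At a point of $O$, the 2-jets of the functions
$g\circ\iota_h$, with $g$ avoiding $B$, form a dense linear subspace of the
finite dimensional space of 2-jets of invariant functions. So some $g$
realizes the 2-jet of the squared distance from $O$. By (\ref{var}), the
critical orbit of $f_{h+tg}$ in $Y_j$ near $O$ is displaced by $O(t^2)$.
Its Hessian on a slice is $\hess f_h+2t\cdot{\rm Id}+O(t^2)$, which is
invertible for small $t>0$. Treating the orbits in turn completes the
induction.
\end{proof}

\section{Nondegenerate Components and the Invariant}

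Call a small $h$ {\it nondegenerate} if $\tM_h$ is a submanifold of $\tB$
whose dimension at each $A$ is $z(A;\ad P)$. By Lemma \ref{local}, this
means that the functions $f_h$ are Morse-Bott, and it implies that $\nu$ is
an index field on $\tM_h$. Regular perturbations are nondegenerate.

\begin{prop}\label{invariance}
The element $E_G(X)=\chi(\tM_h,\nu)\in\Lambda$ is the same for all
sufficiently small nondegenerate $h$. It does not depend on the metric or
on the inner product.
\end{prop}

\begin{proof}
Write $E(h)=\chi(\tM_h,\nu)$. A nondegenerate critical orbit persists under
perturbation, with the same stabilizer and negative representation. So by
Lemma \ref{local}, $E$ is locally constant on the regular perturbations.

We compare two regular perturbations by changing one chart at a time. For a
chart centered at $\hA$, let $U'\subset U$ be the open set where $|x|$ is
less than half the radius of $D$. Let $Y''\subset Y$ be the closed set
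where $|x|$ is at least half the radius. By Lemma \ref{abund}, holonomy
separates the orbit of $\hA$ from the compact set
$(\tM_0\setminus U')\cup\iota_0(Y'')$. Composing a suitable cylinder
function with a cutoff gives a nonnegative admissible function that is
positive at $\hA$ and vanishes near this set. Finitely many such functions
have positive sum on $\tM_0$. Normalizing them gives admissible functions
$\psi_1,\dots,\psi_m$, each with its chart, such that $\sum\psi_j=1$ near
$\tM_0$. By compactness, all sufficiently small $h$ satisfy
\begin{equation}\label{supp}
\tM_h\cap\operatorname{supp}\psi_j\subset U_j',\qquad
\iota_h(Y_j'')\cap\operatorname{supp}\psi_j=\emptyset.
\end{equation}

Let $h,h'$ be regular, and so small that all the perturbations
$$h^{(j)}=h+(\psi_1+\dots+\psi_j)(h'-h)+g,\qquad 0\le j\le m,$$
are small in this sense for $g$ near zero. By repeated use of Lemma
\ref{generic}, there is an arbitrarily small $g$ making all of them
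regular. Local constancy gives $E(h^{(0)})=E(h)$. It also gives
$E(h^{(m)})=E(h')$, since $h^{(m)}=h'+g$ near $\tM_0$.

The perturbations $h^{(j-1)}$ and $h^{(j)}$ agree off the support of
$\psi_j$. By (\ref{supp}), they have the same critical orbits and indices
outside $U'_j$, and their reduced functions agree on $Y''_j$. Shrink $D$
slightly so that no critical point lies on its boundary. Lemmas \ref{local}
and \ref{morse}(ii) now give $E(h^{(j-1)})=E(h^{(j)})$. Hence
$E(h)=E(h')$.

Next let $h$ be nondegenerate, and put $C=\tM_h$. By Lemma \ref{abund},
there is a cylinder function $g$ such that $g|_C$ is $G$-equivariantly
Morse. In each chart, (\ref{var}) is the standard perturbation of a
Morse-Bott function (compare Lemmas 7 and 10 of \cite{bh2}). Thus $h+tg$ is
regular for small $t>0$. Its critical orbits correspond to those of $g|_C$,
with the same stabilizers, and the negative space of each is the sum of
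those of $f_h$ and $g|_C$. By Lemmas \ref{local} and \ref{morse}(i),
$$E(h+tg)=\chi\big(\crit(g|_C),\nu+[N^-]\big)=\chi(C,\nu)=E(h).$$

Finally, the smallness conditions are uniform along a compact path of
metrics or of inner products. Changing the metric does not affect $\tM_h$,
the numbers $\beta^i$, or $\rho$. So the spectral flows in Definition
\ref{index} are constant too. Changing the inner product does not affect
$Y$ or $\nu_Y$, and it changes $f_h$ continuously in $C^2$. So $E_G(X)$ is
locally constant on the convex set of invariant inner products.
\end{proof}

For small regular $h$ and $[A]\in\MM_h$, define
\begin{equation}\label{weight}
\omega(A)=\frac1{|W_G|}\Big(\text{coefficient of }y_{Z(G)}\text{ in }
\chi(G\cdot A,\nu)\Big).
\end{equation}
Here $y_{Z(G)}$ replaces its multiple $y_{Z(G)_0}$ in the basis of
$\Lambda$. Then $|W_G|\la_G(X)$ is the coefficient of $y_{Z(G)}$ in
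$E_G(X)$, so $\la_G(X)$ is an invariant. The choices of $x_0$ and $T$ do
not matter, by isotopy and conjugation. The next result identifies the
other coefficients.

\begin{prop}\label{levi}
We have $E_G(X)=\sum_L|W_L|\,\la_L(X)\,y_{Z(L)}$, where the sum is over all
Levi subgroups.
\end{prop}

\begin{proof}
The tori $Z(L)_0$ are exactly the identity components of intersections of
kernels of roots. If a subtorus fixes a based connection, then the holonomy
lies in its centralizer $L$, and so $Z(L)$ fixes the connection. Thus the
identity component of each stabilizer in $T$ is some $Z(L)_0$. The
characters $w$ in Definition \ref{index} are restrictions of roots. It
follows that $E_G(X)$ is a linear combination of the $y_{Z(L)}$.

Fix $L$, put $S=Z(L)_0$, and let $h$ be small and regular. The fixed set
$\tB^S$ is the space of based $L$-connections, on all $L$-bundles $P_L$.
The restriction $h_L$ of $h$ to it is admissible and small. At such a
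connection $\zeta_h$ is $S$-invariant, so it takes values in $\ad P_L$.
Hence $(\tM_h)^S$ is the based moduli space of $h_L$. Since $\ad P_L$ is a
summand of $\ad P$, the perturbation $h_L$ is regular.

The bundles $V_w$ contained in $\ad P_L$ are those with $w|_S$ trivial. To
compare parities, choose $\Theta$ on $P_L$. The complement of $\ad P_L$ is
complex, so it contributes twice an integer to $\ep$. Thus the index field
for $L$ is $\nu^S$, and Lemma \ref{props}(iv) gives $\pi_SE_G(X)=E_L(X)$.
Now compare the coefficients of $y_{Z(L)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
Only (i)--(iv) remain.

(i) On an irreducible orbit, $\nu$ consists of $\ep$ alone. The orbit is
covered $[\Ga_A:Z(G)]$ times by $G/Z(G)$. On this cover all stabilizers in
$T$ equal $Z(G)$, and the quotient $T\backslash G$ has Euler characteristic
$|W_G|$. Lemma \ref{props}(iii) gives $\omega(A)=(-1)^\ep/[\Ga_A:Z(G)]$.

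(ii) For $U(1)$, the perturbation $h=0$ is regular, and each of the
$|H_1(X;\ZZ)|$ flat connections has $\ep=0$. For $G\times G'$, use the sum
of regular perturbations for the two factors. The based moduli space is the
product and the indices add, so Lemma \ref{props}(i) and (v) apply.

(iii) Use $-h$ on $-X$. The moduli space and the numbers $z$ are unchanged,
while $\rho$ and $\spf$ change sign. The number $z(\Theta;\ad P)$ is even,
because $z=0$ for the trivial real line bundle. By Lemma \ref{local}, $\nu$
is therefore replaced by $-\nu-[T\tM_h]$. Apply Lemma \ref{props}(ii).

(iv) Let $X$ be an integral homology sphere, and pull back a regular
perturbation from $G/Z(G)$ to $G$. The groups $H^1$ and $H^2$ of $X$ with
constant coefficients in $Z(G)$ vanish. So each based $G/Z(G)$-connection
has a unique lift, up to isomorphism, whose curvature has no central part.
This identifies the two based moduli spaces. The extra trivial summand of
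$\ad P$ contributes nothing to $\beta^1$, $z$ or $\spf$. Lemma
\ref{props}(v) gives $\la_G=\la_{G/Z(G)}$.

For $SU(2)$ and $SU(3)$, the trivial connection $\theta$ has index zero by
Lemma \ref{local}, and hence weight zero. Take $\Theta=\theta$ and write
$\SF(\theta,A)=\SF(K_\theta,K_{A,h})$. By (\ref{SF}),
$$\ep\equiv\SF(\theta,A)+\dim G-\dim\Ga_A \mod 2.$$
For $SU(2)$ we get $\la_{SU(2)}=-\sum(-1)^{\SF(\theta,A)}$, summed over the
irreducible orbits. This is Taubes's formula for Casson's invariant
\cite{taubes}, in the form \cite[(1.1)]{clm2}.

For $SU(3)$, the orbits other than $\theta$ form the sets $\MM^*_h$ and
$\MM^r_h$, with stabilizers $\ZZ/3$ and $U(1)$. Consider a reducible orbit
$SU(3)/U(1)$. The points whose stabilizer in $T$ exceeds $Z(G)$ form three
copies of $SO(3)$, each with quotient $S^2$. On each there is a single
bundle $V_w$. It has complex rank two and fiber $\hhp$, the complement of
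$s(u(2)\times u(1))$. Writing $m=m_w$, we find
$6\,\omega(A)=(-1)^\ep(c-6m)$, where the constant $c$ counts the remaining
cells. By Lemma \ref{props}(ii), this expression is unchanged under
$(\ep,m)\mapsto(\ep+1,-m-2)$. Hence $c=-6$ and
$\omega(A)=-(-1)^\ep(m+1)$.

Let $cs$ be the Chern-Simons function in the normalization of \cite{bh1}.
The index theorem gives
$\rho(\hA;V_w)=2\spf(K_\theta,K_\hA;V_w)-4cs(\hA)$; see \cite[\S3]{bhk}.
Since $z(A;V_w)=2$, we get $-2(m+1)=\SF_\hhp(\theta,A)-4cs(\hA)+2$, where
$\SF_\hhp$ counts real dimensions. Therefore
\begin{equation}\label{su3}
\begin{split}
\la_{SU(3)}(X)={}&\sum_{[A]\in\MM^*_h}(-1)^{\SF(\theta,A)}\\
&-\tfrac12\sum_{[A]\in\MM^r_h}(-1)^{\SF(\theta,A)}
\big(\SF_\hhp(\theta,A)-4cs(\hA)+2\big).
\end{split}
\end{equation}
This is the defining formula of Boden and Herald
\cite[Proposition 3]{bh2}. Their small smooth perturbations are admissible
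and small in our sense.
\end{proof}

\noindent{\it Remark.} Spectral flow conventions vary in the literature.
The $(-\ep,\ep)$ convention mentioned in \cite{bh2}, taken literally, would
reverse the sign of the second sum in (\ref{su3}). Invariance forces the
sign obtained here. In the model bifurcation $|v|^4-t|v|^2$ on $\CC$, as
$t$ becomes positive, $\SF_\hhp$ drops by two and an irreducible orbit
appears. With convention (\ref{SF}), its sign is opposite to that of the
reducible, so the two changes in (\ref{su3}) cancel. We understand the
invariant of Boden and Herald with this sign.

\section{The Gluing Construction and the Product Formula}

Let $N=S^2\times[-1,1]$, and write
$$X_1=X_1^\circ\cup N\cup B_+,\qquad X_2=B_-\cup N\cup X_2^\circ,$$
where $B_\pm$ are balls. Choose metrics that restrict to the same product
metric on $N$, and put the basepoints in $N$. Regluing gives
$$X_1\#X_2=X_1^\circ\cup N\cup X_2^\circ,\qquad S^3=B_-\cup N\cup B_+.$$

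Let $V_i\to X_i$ be bundles trivialized off $X_i^\circ$, with the same
fiber $\mathfrak v$. Consider pairs $(a_i,R_i)$ such that $a_i$ is trivial
off $X_i^\circ$, and such that $R_ib$ is supported in $X_i^\circ$ and
depends only on $b|_{X_i^\circ}$. Two such pairs glue to a pair on
$X_1\#X_2$. If their operators are $K_1$ and $K_2$, denote the glued
operator by $K_1\#K_2$. We need additivity of spectral flow for arbitrary
stabilizers. We prove it by rotating the gluing condition, a device used
for eta invariants in \cite{bl}.

\begin{lem}\label{split}
Let $K_i$ and $K_i'$, for $i=1,2$, come from integrable pairs of this kind.
Then $z(K_1\#K_2)=z(K_1)+z(K_2)$, and
$$\spf(K_1\#K_2,K_1'\#K_2')=\spf(K_1,K_1')+\spf(K_2,K_2').$$
\end{lem}

\begin{proof}
On $X_1\sqcup X_2$, regard a form on the two copies of $N$ as a form on $N$
with values in $\mathfrak v\otimes\RR^2$. Let $I$ be rotation of $\RR^2$ by
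a right angle. Let $\kappa:[-1,1]\to[0,1]$ equal $0$ near $-1$ and $1$ near
$1$. For $0\le\varphi\le\pi/2$, add $\varphi\,d\kappa\otimes I$ to the
connection on $N$. Doing this along the linear path from $K_1\oplus K_2$ to
$K'_1\oplus K'_2$ gives a family $K(t,\varphi)$ of bounded symmetric
perturbations of one operator.

The transformation $\exp(\varphi\kappa I)$ removes the added term on $N$
and rotates the gluing at one end by $\varphi$. So $K(t,\pi/2)$ is
unitarily equivalent to the sum of the glued path on $X_1\#X_2$ and a
constant operator on $S^3$. By homotopy invariance, the second assertion
follows if the spectral flow in $\varphi$ vanishes at $t=0$ and $t=1$.

Fix $t=0$ or $1$. The added term is flat, so the relation $Qd=0$ holds for
all $\varphi$. Let $M_-$ be the union of $X_1^\circ$, $B_-$ and both necks,
and let $M_+$ be the union of $X_2^\circ$, $B_+$ and both necks. The groups
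$H^0=\ker d$ and $H^1=\ker Q/\im d$ make sense on $M_\pm$, by the support
condition on $R_i$. They do not depend on $\varphi$, because the added term
can be gauged away on $M_\pm$. On the necks $Q=*d$, and closed 1-forms are
exact. The usual patching argument gives an exact sequence
\begin{multline*}
0\to H^0\to H^0(M_-)\oplus H^0(M_+)\to\mathfrak v\otimes\RR^2\\
\to H^1\to H^1(M_-)\oplus H^1(M_+)\to0.
\end{multline*}
Hence $\beta^1-\beta^0$ does not depend on $\varphi$. On $S^3$ we have
$\beta^1-\beta^0=-\dim\mathfrak v$. Comparing $\varphi=0$ with
$\varphi=\pi/2$ therefore proves that $z$ is additive.

Now let $\varphi$ be near a given $\varphi_0$, and suppose that $\beta^0$
is smaller by $j$ at $\varphi$ than at $\varphi_0$. Then so is $\beta^1$,
and $K(t,\varphi)$ has exactly $2j$ small nonzero eigenvalues. On the other
hand, $d^*d$ has $j$ small positive eigenvalues $\sigma^2$ on sections.
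Each eigensection $\xi$ gives eigenvectors $(\xi,\pm d\xi/\sigma)$ of
$K(t,\varphi)$ with eigenvalues $\pm\sigma$. These account for all $2j$
eigenvalues. So the spectral flow from $\varphi_0$ to $\varphi$ is zero,
and the lemma follows.
\end{proof}

\begin{prop}\label{mult}
$E_G(X_1\#X_2)=E_G(X_1)\,E_G(X_2)$.
\end{prop}

\begin{proof}
By Lemma \ref{generic}, choose small regular $h_i$ on $X_i$ avoiding a
fixed ball slightly larger than $X_i\setminus X_i^\circ$. As in \cite{bh2},
we use the small admissible function $h=h_1+h_2$ on $X_1\#X_2$. Perturbed
flat connections are flat on the necks and balls, and the framing
trivializes them there. So gluing gives an equivariant bijection
$$\tM_{h_1}(X_1)\times\tM_{h_2}(X_2)\longrightarrow\tM_h(X_1\#X_2),\qquad
(A_1,A_2)\mapsto A_1\#A_2.$$
It is a smooth map into $\tB$. It is an embedding, because its composition
with holonomy is one by Lemma \ref{abund}. The dimension of its image is
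$z(A_1)+z(A_2)$, which equals $z(A_1\#A_2)$ by Lemma \ref{split}. Thus $h$
is nondegenerate. By Proposition \ref{invariance} and Lemma \ref{props}(i),
it remains to prove
\begin{equation}\label{addindex}
\nu(A_1\#A_2)=\nu(A_1)|_S+\nu(A_2)|_S,
\end{equation}
where $S$ is the identity component of $T\cap\Ga_{A_1}\cap\Ga_{A_2}$.

Choose flat connections $\hA_i$ fixed by $S$ and close to $A_i$. They are
as close as we like once the $h_i$ are small enough. On the larger ball
both connections are flat. Comparing their parallel transports from the
basepoint gives a gauge transformation there that takes $\hA_i$ to $A_i$,
commutes with $S$, and is $C^1$ close to the identity. After cutting off
its logarithm, we may assume that $\hA_i=A_i$ off $X_i^\circ$. Then
$\hA_1\#\hA_2$ is a valid choice of nearby flat connection for $A_1\#A_2$.

The terms $\spf$ and $z$ in $m_w$ are additive by Lemma \ref{split}. The
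term $\rho$ is additive by the following argument, also used in \cite{bhk}.
The flat bundle extends over the 1-handle cobordism from $X_1\sqcup X_2$ to
$X_1\#X_2$. The second homology of this cobordism, twisted or not, comes
from its boundary, so both signatures vanish. By \cite[II, Theorem 2.4]{aps},
the $\rho$ invariant of the boundary is, up to sign, the rank times the
signature minus the twisted signature. Hence it is zero.

For the parity, gauge transform $\Theta_i$ so that it equals $A_i$ off
$X_i^\circ$ and has based holonomy in $T$. This is possible because $G$ is
connected. Then $\Theta_1\#\Theta_2$ is flat and reduces to $T$, and Lemma
\ref{split} shows that $\ep$ is additive. This proves (\ref{addindex}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Expand both sides of Proposition \ref{mult} using Proposition \ref{levi}.
The product $y_{Z(L_1)}y_{Z(L_2)}$ is a nonzero multiple of $y_{Z(G)}$
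exactly when $(L_1,L_2)$ is complementary. In that case it equals
$$y_{Z(L_1)\cap Z(L_2)}=y_{Z(G)}\big/[Z(L_1)\cap Z(L_2):Z(G)].$$
Comparing the coefficients of $y_{Z(G)}$ gives the theorem.
\end{proof}

\noindent{\it Remark.} On an integral homology sphere, the Levi subgroup
with roots $\pm\alpha$ contributes $2\la_{SU(2)}(X)y_\alpha$ to $E_G(X)$.
For simple $G$ of rank two, the coefficient in (\ref{bh}) is therefore
$(4/|W_G|)\sum1/i(\alpha,\alpha')$. The sum is over ordered pairs of
distinct positive roots, and $i(\alpha,\alpha')$ is the index of their span
in the root lattice. It equals $6$, $11$ and $23$ for $SU(3)$, $Sp(2)$ and
$G_2$, which gives the values in the introduction.

If $G$ has semisimple rank $s$ and $\la_{SU(2)}(X)\neq0$, then expanding
$E_G(X)^k$ shows that $\la_G$ of the $k$-fold connected sum of $X$ is a
polynomial in $k$ of degree exactly $s$. Indeed,
$(\sum_{\alpha>0}y_\alpha)^s$ is a positive multiple of $y_{Z(G)}$. In
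particular, none of the invariants $\la_G$ vanishes identically.

\begin{proof}[Proof of Theorem \ref{unitary}]
Put $c_n(X)=n!\,\la_{U(n)}(X)$. The Levi subgroups of $U(n)$ correspond to
partitions $\mathcal P$ of $\{1,\dots,n\}$. By Proposition \ref{exist}(ii),
$|W_L|\la_L=\prod_{B\in\mathcal P}c_{|B|}$. Given two partitions, form the
bipartite graph whose vertices are their blocks and whose $j$th edge joins
the two blocks containing $j$. The group $Z(L_1)\cap Z(L_2)$ is a torus
whose dimension is the number of components of this graph. So the pair is
complementary exactly when the graph is connected with $n+1$ vertices, that
is, a tree. The index in Theorem \ref{main} is then one.

Thus $c_n(X_1\#X_2)$ is the weighted number of bipartite trees with $n$
labeled edges, where a vertex of color $i$ and valence $d$ has weight
$c_d(X_i)$. The series $F_{X_1\#X_2}(t)=\sum nc_nt^n/n!$ is the exponential
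generating function of such trees with one marked edge. Put
$$\phi_i(x)=\sum_{d\ge1}c_d(X_i)\frac{x^{d-1}}{(d-1)!}
=\frac{F_{X_i}(x)}{x}.$$
Let $x_i(t)$ be the generating function for a branch at a vertex of color
$i$, meaning an edge together with everything beyond it. Decomposing a
branch at its first vertex gives $x_1=t\phi_2(x_2)$ and
$x_2=t\phi_1(x_1)$. Decomposing a tree at its marked edge gives
$$u:=F_{X_1\#X_2}(t)=t\,\phi_1(x_1)\phi_2(x_2).$$
Hence $u=F_{X_1}(x_1)=F_{X_2}(x_2)$ and $ut=x_1x_2$. Expressing $t$, $x_1$
and $x_2$ in terms of $u$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{additive}]
By Theorem \ref{unitary}, the series $\log(F_X^{-1}(u)/u)$ is additive. By
Lagrange inversion, its coefficient of $u^k$, for $k\ge1$, is $1/k$ times
the coefficient of $x^k$ in $(x/F_X(x))^k$. Take $k=n-1$ and multiply by
$-1/n$. For an integral homology sphere we have
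$F_X(x)/x=1+\sum_{j\ge2}j\la_{SU(j)}(X)x^{j-1}$, and the remaining
statements follow from the binomial series.
\end{proof}

\end{document}
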